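\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\Hs}{\mathfrak H}
\newcommand{\sE}{\mathsf E}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sP}{\mathsf P}
\newcommand{\sT}{\mathsf T}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Instability of photon shells and of ultracompact equilibria\\ of the Einstein--Vlasov system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Einstein--Vlasov system governs a self-gravitating collisionless gas in general relativity. We prove linear instability of its static, spherically symmetric, compactly supported solutions in two settings, under a mild regularity assumption. For massless particles, where these solutions model Wheeler's geons, every solution has an exponentially growing mode, and a solution with $\ell$ shells has at least $\ell$ of them. No monotonicity is required, and a central black hole is allowed. For particles of any mass, a solution with a regular centre which is non-increasing in the particle energy has a growing mode as soon as it has a light ring. In particular, stable solutions of this kind satisfy $2m/r<2/3$.
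\end{abstract}

\tableofcontents

\section{Introduction}
We prove that collisionless matter which is compact enough to trap light is linearly unstable, in two settings. The model is the spherically symmetric Einstein--Vlasov system, in units with $G=c=1$. In Schwarzschild coordinates the metric is
\[
-N^2dt^2+A^{-1}dr^2+r^2d\Omega^2,\qquad A=1-\frac{2m}{r},\qquad N=n\sqrt A,
\]
with unknown functions $m(t,r)$ and $n(t,r)$. The particles have rest mass $m_0\ge0$ and density $f(t,r,p,L)\geq0$, where $p\in\mathbb R$ is the momentum conjugate to $r$ and $L>0$ is the squared angular momentum. Their Hamiltonian is
\[
H=nh,\qquad h=h(r,p,L,m)=\sqrt A\,\sqrt{m_0^2+Ap^2+L/r^2}.
\]
With $d\mu=4\pi^2dp\,dL$ and $h_m=\partial h/\partial m$, the system consists of the Vlasov equation
\begin{equation}\label{eq:vlasov}
\partial_tf+\partial_pH\,\partial_rf-\partial_rH\,\partial_pf=0
\end{equation}
and the three components of Einstein's equations in the $(t,r)$-plane,
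\begin{equation}\label{eq:einstein}
\partial_rm=\int hf\,d\mu,\qquad
\partial_r\log n=-\int h_mf\,d\mu,\qquad
\partial_tm=-\int h\,\partial_pH\,f\,d\mu .
\end{equation}
The angular components follow from these. See \cite{Rein} for background.

\paragraph{Novelty of the results.} Three features should be pointed out.

\emph{All photon shells:} numerical experiments have led to the conjecture that every static solution with $m_0=0$ is unstable \cite{AC,Gundlach2}. We prove this, and bound from below both the growth rate and the number of growing modes.

\emph{No monotonicity:} in the massless case $f$ need not decrease with the particle energy, so the usual energy principle is not available. No spectral hypothesis is left to be checked.

\emph{An explicit threshold:} for massive particles we show that a single light ring forces a monotone equilibrium to be unstable. No parameter has to be large, and the anisotropy is arbitrary.

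\subsection{Main results}
\paragraph{The physical setting.} We work on $r>2M_0$ with $m=M_0$ at $r=2M_0$. Either $M_0=0$ and the centre is regular, or $M_0>0$ and the matter surrounds a Schwarzschild black hole. We treat two cases in parallel: the \emph{massless case} and the \emph{monotone case}.

\paragraph{The equilibrium.} For a static solution we denote the Hamiltonian by $E$ and call it the particle energy.

\begin{definition}[Admissible equilibrium]\label{def:adm}
A static solution $(f^0,m,n)$, with $m,n$ Lipschitz, $A>0$, $\inf n>0$ and $n(\infty)=1$, is \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(i)] $f^0\geq0$ is nontrivial, even in $p$ and has bounded support. If $M_0>0$, it vanishes for $r$ near $2M_0$.
\item[(ii)] There is a function $\phi(r,p,L)$, even in $p$ and constant along particle trajectories, such that
\begin{equation}\label{eq:adm}
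\partial_rf^0=\phi\,\partial_rE,\qquad \partial_pf^0=\phi\,\partial_pE,\qquad
\int\big(Ef^0+E^2|\phi|\big)\,d\mu\le Cr^2 ,
\end{equation}
where derivatives are taken in the weak sense.
\end{enumerate}
It is \emph{monotone} if $\phi\le0$.
\end{definition}

If $f^0=F(E,L)$ then $\phi=\partial_EF$. The definition is a regularity requirement: Section~\ref{sec:examples} shows that it covers all $C^2$ solutions compactly supported in $r>2M_0$, as well as the usual polytropes.

The \emph{radial support} is the support of $m'$. We write $R$ for its largest point and $M=m(R)$ for the total mass. The equilibrium \emph{has $\ell$ shells} if the radial support is a union of $\ell$ nonempty compact sets with disjoint convex hulls. The endpoints of these hulls are the \emph{edges} of the shells. One may always take $\ell=1$. A \emph{light ring} is a radius carrying circular null geodesics, that is, a critical point of $N/r$.

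\paragraph{The main results.}
\begin{definition}[Spectral instability]
A \emph{growing mode} is a nonzero solution of the linearised system \eqref{eq:lin} below, with time dependence $e^{\lambda t}$ and $\lambda>0$. An equilibrium which has one is \emph{spectrally unstable}.
\end{definition}

The coordinates are completely fixed, so a growing mode is never a gauge artefact.

\begin{theorem}[Spectral instability: massless case]\label{thm1}
Let $m_0=0$ and $M_0\ge0$. Every admissible equilibrium is spectrally unstable. More precisely, $R\le3M$ and there is a growing mode with
\begin{equation}\label{eq:rate}
\lambda>\lambda_0:=\frac{\sqrt{M(3M-R)}}{R^2}.
\end{equation}
An equilibrium with $\ell$ shells has at least $\ell$ linearly independent growing modes.
\end{theorem}

\begin{theorem}[Spectral instability: monotone case]\label{thm2}
Let $m_0\geq0$ and $M_0=0$. Every monotone admissible equilibrium with a light ring is spectrally unstable. Equivalently, one without growing modes satisfies
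\[
3m(r)+4\pi r^3p_{\rm rad}(r)<r\qquad\text{for all }r>0,
\]
where $p_{\rm rad}\ge0$ is the radial pressure.
\end{theorem}

\begin{remark}
In \cite{Gundlach2} the conjecture is formulated as saying that all static massless solutions have exactly one growing mode. Theorem~\ref{thm1} proves the instability. Together with Section~\ref{sec:examples} it also shows that the count fails for nested shells. We do not prove that a single shell has only one growing mode. Both theorems are linear statements about spherically symmetric equilibria.
\end{remark}

The proofs follow the strategy used by Ben-Artzi and Holding \cite{BH} for non-monotone plasmas, which builds on \cite{Lin,LS,BA}. One inverts the linearised Vlasov equation by averaging along trajectories and inserts the result into the field equations, written in a hyperbolic gauge. This gives a self-adjoint but strongly indefinite system in the space variable, depending on $\lambda$. One counts the negative eigenvalues of a Schur complement for small and for large $\lambda$. If the counts differ there is a kernel in between, and the equations that were left out are recovered from conservation laws.

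In \cite{BH} the difference of the counts is a hypothesis. It is hard to verify, because without monotonicity the averaging term has no sign. For massless particles two invariances overcome this. By \emph{conformal invariance} the particles do not feel one of the two metric unknowns, and this unknown carries the negative definite block of the system. By \emph{diffeomorphism invariance} the averaging term can be evaluated exactly on gauge modes. We pose the problem on the convex hull of the radial support, with boundary conditions which the gauge modes violate. On them the quadratic form reduces to a negative square plus boundary terms, and these have the right sign because the particles are trapped. This gives $\ell+1$ negative eigenvalues at $\lambda=0$, against at most one for large $\lambda$.

In the monotone case the reduction is simpler, and the work lies in finding a negative direction. The light ring may lie deep inside an arbitrary halo. We construct a trial function from two supersolutions of a Riccati equation, matched at the outermost light ring.

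\subsection{Previous results}
\paragraph{Existence theory.} Wheeler \cite{Wheeler} introduced geons, bodies of radiation held together by their own gravity, and raised the question of their stability. Static massless Vlasov shells were found numerically in \cite{AC}, constructed by Andr\'easson, Fajman and Thaller \cite{AFT}, and studied further in \cite{Gundlach1}. Andr\'easson \cite{A21} constructed any number of nested shells around a black hole. He also proved the bound $2m/r\le8/9$ for static solutions \cite{A08} and showed that massive shells approach it \cite{A07}. Theorem~\ref{thm2} lowers this bound to $2/3$ for stable monotone equilibria.

\paragraph{Stability theory.} The energy principle for monotone equilibria is due to Ipser and Thorne \cite{IT}. Had\v zi\'c, Lin and Rein \cite{HLR} proved that isotropic monotone equilibria of massive particles are unstable when the central redshift is large enough. G\"unther, Rein and Straub \cite{GRS} derived a Birman--Schwinger principle and proved linear stability of small massive shells around a black hole. For massless particles the evidence known to us is numerical: the time evolutions of Akbarian and Choptuik \cite{AC}, and Gundlach's computation of the spectrum for two single shells \cite{Gundlach2}.

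Following Keir \cite{Keir}, it was conjectured that horizonless objects with light rings are unstable \cite{Cardoso,CBH}. The mechanism proposed there is nonlinear and involves high angular frequencies. Theorem~\ref{thm2} confirms the predicted instability for monotone spherical Vlasov matter through a different mechanism, which is linear and radial. Non-radial instabilities of infinitely thin shells are studied in \cite{PSP}.

Some further ingredients have classical antecedents. The negative sign of the conformal factor in the gravitational action goes back to \cite{GHP}, and boundary conditions which fix the area and the mass to \cite{BY}. Inside the light ring we use a trial displacement of Chandrasekhar \cite{Ch}. Lemma~\ref{lem:BS} is a version of the known criteria \cite{IT,HLR,GRS}, proved here under our hypotheses.

\subsection{The linearised system}
Let $\Hs=L^2(|\phi|\,dr\,d\mu)$ and $\D=\partial_pE\,\partial_r-\partial_rE\,\partial_p$. We write the perturbation as
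\[
(\delta f,\delta m,\delta n)=e^{\lambda t}(\phi k,\eta,n\nu).
\]
Then $\delta H=e^{\lambda t}\chi$ with $\chi=E\nu+nh_m\eta$, and \eqref{eq:vlasov}--\eqref{eq:einstein} linearise to
\begin{subequations}\label{eq:lin}
\begin{align}
(\lambda+\D)(k-\chi)&=-\lambda\chi,\label{eq:lin1}\\
\partial_r(n\eta)&=\int E\phi k\,d\mu,\qquad \eta(2M_0)=0,\label{eq:lin2}\\
\partial_r\nu&=-\int h_m\phi k\,d\mu-\eta\int h_{mm}f^0d\mu,\qquad \nu(R)=0,\label{eq:lin3}\\
\lambda n\eta&=-\int E\,\partial_pE\,\phi k\,d\mu.\label{eq:lin4}
\end{align}
\end{subequations}
Solutions are sought with $k\in\Hs$, $k-\chi$ in the domain of $\D$, and $\eta,\nu\in H^1$.

\subsection{Organisation of the paper}
Section~\ref{sec:background} collects facts about equilibria and about $\D$. Each case is reduced to a self-adjoint family in Section~\ref{sec:equiv}, whose spectrum is analysed in Section~\ref{sec:solving}. The theorems are proved in Section~\ref{sec:proofs}. The functional-analytic properties of the operators are established in Section~\ref{sec:properties}, and Section~\ref{sec:examples} gives examples.

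\section{Background, Definitions and Notation}\label{sec:background}
\subsection{Basic facts about equilibria}
The squared radial and tangential velocities of a particle are $a=N^2Ap^2/E^2$ and $b=N^2L/(r^2E^2)$, so that $a+b\le1$. Differentiating $h$ gives
\begin{equation}\label{eq:hm}
nh_m=-\frac{E(1+a)}{rA},\qquad nh_{mm}=-\frac{E(1-a)^2}{r^2A^2}.
\end{equation}
A dot always denotes $r\,d/dr$. We set $\av{g}=n^{-1}\int gEf^0d\mu$ and
\[
\mathcal E=\av1,\quad P=\av a,\quad T=\av b,\quad W=\mathcal E+P,\quad
(w,y,z)=\frac{(W,P,T)}{A},\quad X=\frac{\dot N}{N}.
\]
Thus $P=4\pi r^2p_{\rm rad}$ and $w\ge2y\ge0$. By \eqref{eq:adm}, $\mathcal E,P,T$ are Lipschitz and $O(r^2)$. Hence $m,n\in W^{2,\infty}_{\rm loc}$ and the particle flow is well defined. The static field equations read
\begin{equation}\label{eq:static1}
\dot n=wn,\qquad \dot A=2(X-w)A,\qquad X=\frac{m}{rA}+y.
\end{equation}
In particular $X\geq0$, and light rings are the radii where $X=1$, that is, where $3m+rP=r$.

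Since $\partial_pE\,\partial_rf^0=\partial_rE\,\partial_pf^0$ and $p\,\partial_pE=Ea$, an integration by parts gives $\partial_r(nP)=-\int\partial_rE\,f^0d\mu$. Here $r\partial_rE=E(X-b+a(X-w))$. This yields the first of the following identities, and the other two follow from it and \eqref{eq:static1}:
\begin{equation}\label{eq:static2}
\dot P=T-WX,\qquad \dot y=z-wX+2y(w-X),\qquad \dot X=-X(1+2X)+(1+X)w+z.
\end{equation}

\subsection{Averaging along trajectories}
By \eqref{eq:adm}, $f^0$ is invariant under the flow, and $\phi=0$ almost everywhere on $\{f^0=0\}$. So almost every trajectory on which $\phi\neq0$ is bounded and complete. The flow preserves $|\phi|\,dr\,d\mu$, and we regard $\D$ as the generator of the resulting unitary group on $\Hs$. It is skew-adjoint, commutes with $\operatorname{sgn}\phi$ and reverses parity in $p$. By \eqref{eq:adm} its domain contains $\zeta(r)E$ and $r\zeta(r)p$ for all Lipschitz $\zeta$. As in \cite{BH}, let
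\[
\Q^\lambda=\lambda^2(\lambda^2-\D^2)^{-1}\quad(\lambda>0),
\]
and let $\Q^0$ be the orthogonal projection onto $\ker\D$.

\begin{lemma}\label{lem:Q}
(a) The operators $\Q^\lambda$ and $\mathcal P^\lambda:=(1-\Q^\lambda)^{1/2}$ are self-adjoint contractions which preserve parity and commute with $\operatorname{sgn}\phi$. They are strongly continuous in $\lambda\in[0,\infty)$, and $\mathcal P^\lambda\to0$ strongly as $\lambda\to\infty$.

(b) If $\chi\in\Hs$ is even in $p$ and $\lambda>0$, then \eqref{eq:lin1} has a unique solution $k$. Its even part is $(1-\Q^\lambda)\chi$.
\end{lemma}
\begin{proof}
Part (a) follows from the spectral theorem and dominated convergence. For (b), $k=\chi-\lambda(\lambda+\D)^{-1}\chi$, and $\lambda(\lambda+\D)^{-1}=\Q^\lambda-\lambda\D(\lambda^2-\D^2)^{-1}$. The last operator reverses parity.
\end{proof}

\section{An equivalent problem}\label{sec:equiv}
\subsection{The massless case}
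Throughout the massless case we use the coordinate $x$ given by $dx=dr/(nA)$. A prime denotes $d/dx$, and $p$ is the momentum conjugate to $x$. This change of variables is canonical, so it preserves the phase space measure and $\D$. We put
\[
\omega=\log N,\qquad u=\log(N/r),\qquad s=r'/r>0 .
\]
Then $\omega'=u'+s=sX\geq0$ and $E=\sqrt{p^2+Le^{2u}}$.

\subsubsection{The conformal gauge}
Consider time dependent metrics $e^{2\omega}(-dt^2+dx^2)+r^2d\Omega^2$, with $\omega=u+\log r$. The Hamiltonian $H=\sqrt{p^2+Le^{2u}}$ depends on $u$ but not on $r$. Define
\[
\sE=\int Hf\,d\mu,\qquad \sJ=\int pf\,d\mu,\qquad \sP=\int\frac{p^2}{H}f\,d\mu,\qquad \sT=\sE-\sP .
\]
The Vlasov equation implies
\begin{equation}\label{eq:cons}
\partial_t\sE+\partial_x\sJ=\sT\,\partial_tu,\qquad \partial_t\sJ+\partial_x\sP=-\sT\,\partial_xu .
\end{equation}
Let $\partial_\pm=\partial_x\pm\partial_t$ and $\Box=\partial_+\partial_-$, and set
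\begin{align*}
F_1&=\Box(r^2/2)-r^2e^{2u}+\sT,\qquad F_2=3\Box r+r\Box u-re^{2u},\\
C_\pm&=r\big(\partial_\pm^2r-2\partial_\pm\omega\,\partial_\pm r\big)+\sE+\sP\mp2\sJ .
\end{align*}
The three components of Einstein's equations in the $(t,x)$-plane are $F_1=C_+=C_-=0$, while $F_2=0$ says that the scalar curvature vanishes.

By \eqref{eq:cons}, $\partial_\mp(\sE+\sP\mp2\sJ)=\partial_\pm\sT-2\sT\,\partial_\pm u$. The remaining part of $C_\pm$ equals $\partial_\pm^2(r^2/2)-3(\partial_\pm r)^2-\partial_\pm u\,\partial_\pm(r^2)$. Differentiating it, we obtain the Bianchi identity
\begin{equation}\label{eq:bianchi}
\partial_\mp C_\pm=\partial_\pm F_1-2F_1\,\partial_\pm u-2F_2\,\partial_\pm r .
\end{equation}

The equilibrium satisfies $F_1=C_\pm=0$, hence also $F_2=0$. It follows that $r,u\in W^{3,\infty}_{\rm loc}$ as functions of $x$. At a point where $\sE=0$ these equations give
\begin{equation}\label{eq:vacuum}
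s'=s^2+2su',\qquad u''+3s'=2su' .
\end{equation}

\begin{lemma}[Trapping]\label{lem:trap}
The radial support does not contain $r=0$. Moreover, $u'\le0$ at the inner edge and $u'\ge0$ at the outer edge of each shell.
\end{lemma}
\begin{proof}
If $M_0=0$, then $u\to\infty$ as $r\to0$, and $u'=s(X-1)<0$ for small $r$. So at any small enough radius, $u$ exceeds all its values further out. A trajectory through such a radius has no outer turning point and is unbounded. Hence $f^0=0$ there.

Next, $\sP\geq0$ is continuous, vanishes at every edge and satisfies $\sP'=-u'\sT$ with $\sT\geq0$. If $u'<0$ at an outer edge, then $\sP$ is non-decreasing, and therefore zero, just to the left of it. This is impossible, since the edge belongs to the radial support. Inner edges are treated in the same way.
\end{proof}

At $r=R$ we have $\omega'=M/R^2$ and $u'=(3M-R)/R^2$. Thus $R\le3M$, and
\begin{equation}\label{eq:lambda0}
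u'\omega'=\lambda_0^2\qquad\text{at }r=R.
\end{equation}

\subsubsection{Reformulating Einstein's equations}
Let $I=[x_-,x_+]$ be the convex hull of the radial support. We perturb by $\delta u=e^{\lambda t}\psi$, $\delta r=e^{\lambda t}r\sigma$ and $\delta f=e^{\lambda t}\phi k$. The linearised Vlasov equation is \eqref{eq:lin1} with
\[
\chi=\kappa\psi,\qquad \kappa=Le^{2u}/E\in[0,E].
\]
By Lemma~\ref{lem:Q}(b), $\delta\sT=e^{\lambda t}\K^\lambda\psi$, where
\[
\K^\lambda\psi=q\psi+\int\kappa\phi\,(1-\Q^\lambda)(\kappa\psi)\,d\mu,\qquad
q=\int\Big(2\kappa-\frac{\kappa^2}{E}\Big)f^0d\mu .
\]
This formula also defines $\K^0$. The linearisations of $F_1=0$ and $rF_2=0$ are
\begin{subequations}\label{eq:sys}
\begin{align}
(r^2\sigma)''-(\lambda^2r^2+2N^2)\sigma-2N^2\psi+\K^\lambda\psi&=0,\label{eq:sys1}\\
r^2\psi''-(\lambda^2r^2+2N^2)\psi+3(r^2\sigma')'-3\lambda^2r^2\sigma&=0.\label{eq:sys2}
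\end{align}
\end{subequations}
We require the area and the mass of the two boundary spheres to be unperturbed, which means that
\begin{equation}\label{eq:bc}
\sigma=0,\qquad\sigma'=s\psi\qquad\text{at }x_\pm .
\end{equation}
The solutions of \eqref{eq:sys}--\eqref{eq:bc} are exactly the critical points in $H^1(I)\times H_0^1(I)$ of
\begin{equation}\label{eq:form}
\begin{aligned}
\mathfrak m^\lambda[\psi,\sigma]={}&\int_I\big(\psi\,\K^\lambda\psi-2N^2\psi^2\big)dx+\big[r^2s\psi^2\big]_{x_-}^{x_+}\\
&-2\int_I\big((r^2\sigma)'\psi'+(\lambda^2r^2+2N^2)\sigma\psi\big)dx-3\int_Ir^2\big(\sigma'^2+\lambda^2\sigma^2\big)dx ,
\end{aligned}
\end{equation}
the second condition in \eqref{eq:bc} being the natural one. Critical points lie in $H^2\times H^2$. The last term of \eqref{eq:form} is negative definite, whatever the sign of $\phi$. We may therefore form the Schur complement
\[
\mathfrak s^\lambda[\psi]=\max_{\sigma\in H_0^1(I)}\mathfrak m^\lambda[\psi,\sigma],\qquad\psi\in H^1(I),\quad\lambda\geq0.
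\]
By Lemma~\ref{lem:S}, this is the form of a self-adjoint operator $\mathcal S^\lambda$ in $L^2(I)$ with discrete spectrum $\Lambda_1(\lambda)\le\Lambda_2(\lambda)\le\cdots$, and each $\Lambda_j$ is continuous on $[0,\infty)$. A function $\psi$ lies in $\ker\mathcal S^\lambda$ if and only if $\psi$ and its maximiser $\sigma$ solve \eqref{eq:sys}--\eqref{eq:bc}.

\subsection{The monotone case}
Throughout the monotone case $M_0=0$, we use Schwarzschild coordinates, and a prime denotes $d/dr$. Given $k\in\Hs$, solve \eqref{eq:lin2} and \eqref{eq:lin3} for $\eta$ and $\nu$, and put $\G k=E\nu+nh_m\eta$. The operator $\G$ annihilates odd functions and takes values in the even ones. By Lemma~\ref{lem:G} it is compact and self-adjoint on $\Hs$, with
\begin{equation}\label{eq:Gform}
-(\G k,k)_{\Hs}=\iint\big(2nh_m\eta\,\phi k+nh_{mm}\eta^2f^0\big)\,d\mu\,dr .
\end{equation}
The equivalent problem is to find $\lambda>0$ such that $1$ is an eigenvalue of $\mathcal P^\lambda\G\mathcal P^\lambda$.

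\section{Solving the equivalent problem}\label{sec:solving}
\subsection{The massless case}
\subsubsection{The spectrum for large $\lambda$}
\begin{lemma}\label{lem:large}
$\Lambda_2(\lambda)>0$ for all sufficiently large $\lambda$.
\end{lemma}
\begin{proof}
Let $\lambda\ge1$ and $\|g\|_\lambda^2=\int_I(g'^2+\lambda^2g^2)\,dx$. Split $\psi=\psi_0+\psi_1$, where $\psi_0\in H_0^1(I)$ and $\psi_1''=\lambda^2\psi_1$. The two parts are orthogonal for $\|\cdot\|_\lambda$. Take $\sigma=-c_0\psi_0/r^2$ with $c_0>0$. Then
\[
-2\int_I\big((r^2\sigma)'\psi'+\lambda^2r^2\sigma\psi\big)=2c_0\|\psi_0\|_\lambda^2,\qquad
3\int_Ir^2(\sigma'^2+\lambda^2\sigma^2)\le Cc_0^2\|\psi_0\|^2_\lambda .
\]
Fix $c_0=1/C$. Since $\K^\lambda$ is bounded on $L^2(I)$ uniformly in $\lambda$,
\begin{equation}\label{eq:lower}
\mathfrak s^\lambda[\psi]\ge\mathfrak m^\lambda[\psi,\sigma]\ge c_0\|\psi_0\|_\lambda^2-C'\big(\|\psi_0\|_{L^2}^2+\|\psi_1\|_{L^2}^2\big)+\big[r^2s\psi^2\big]_{x_-}^{x_+},
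\end{equation}
with constants independent of $\lambda\geq1$. If $\psi(x_-)=0$ then $|\psi_1(x)|\le|\psi(x_+)|e^{-\lambda(x_+-x)}$, so $\|\psi_1\|^2_{L^2}\le\psi(x_+)^2/(2\lambda)$. For large $\lambda$ the form $\mathfrak s^\lambda$ is thus positive definite on a subspace of codimension one.
\end{proof}

\subsubsection{Gauge modes}
Call $J\subset I$ a \emph{block} if it is a closed interval, $\sE=0$ at its endpoints, and almost no trajectory with $f^0>0$ crosses them. Then $\K^\lambda$ acts on $L^2(J)$. We write $\mathfrak m_J^\lambda$ for \eqref{eq:form} with $J$ in place of $I$.

\begin{lemma}\label{lem:gauge}
Let $J$ be a block, $\lambda\geq0$, $\xi''=\lambda^2\xi$ on $J$, and $\psi=\xi'+u'\xi$.

(a) The pair $(\psi,s\xi)$ solves \eqref{eq:sys} on $J$.

(b) Let $\sigma\in H^1(J)$ be arbitrary, $\tilde\sigma=\sigma-s\xi$ and $\Gamma=\lambda^2-u'\omega'$. Then
\[
\mathfrak m^\lambda_J[\psi,\sigma]=-3\int_Jr^2\big(\tilde\sigma'^2+\lambda^2\tilde\sigma^2\big)dx
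+\Big[\frac{r^2\Gamma}{s}\big(\tilde\sigma^2-\sigma^2\big)-2r^2(3s+u')\sigma\psi\Big]_{\partial J},
\]
where $[\,\cdot\,]_{\partial J}$ is the value at the right endpoint minus the value at the left one.
\end{lemma}
\begin{proof}
(a) For functions $\tau,\xi$ of $x$ with $\tau'=\lambda\xi$, direct differentiation gives
\begin{equation}\label{eq:gaugeV}
(\lambda+\D)(\tau E-\xi p)=(\lambda\tau-\xi')E+\kappa(\xi'+u'\xi).
\end{equation}
Let $\lambda>0$ and $\tau=\xi'/\lambda$. Then $k=\D(\tau E-\xi p)$ solves \eqref{eq:lin1} with $\chi=\kappa\psi$. Taking even parts,
\[
\phi(1-\Q^\lambda)(\kappa\psi)=-\phi\,\D(\xi p)=\xi\,\partial_xf^0-\xi'p\,\partial_pf^0 .
\]
This persists for $\lambda=0$, as one sees by letting $\lambda\to0$ with fixed Cauchy data for $\xi$. Multiply by $\kappa$ and integrate by parts, using $\partial_x\kappa=u'(2\kappa-\kappa^2/E)$ and $\partial_p(p\kappa)=\kappa^2/E$. The result is $\K^\lambda\psi=\xi\sT'+2\xi'\sT$. Consequently the variation of $F_i$ under $\delta u=e^{\lambda t}\psi$, $\delta r=e^{\lambda t}r'\xi$ equals $e^{\lambda t}(\xi F_i'+2\xi'F_i)$, for $i=1,2$. It vanishes because the equilibrium has $F_i=0$.

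(b) Expand the form about the solution $(\psi,s\xi)$ and integrate by parts. This gives
\[
\mathfrak m_J^\lambda[\psi,\sigma]=-3\int_Jr^2(\tilde\sigma'^2+\lambda^2\tilde\sigma^2)\,dx
+\Big[r^2s\psi^2-(r^2s\xi)'\psi-r^2\big(\psi'+3(s\xi)'\big)(\sigma+\tilde\sigma)\Big]_{\partial J}.
\]
On $\partial J$, the relations \eqref{eq:vacuum} yield
\[
(r^2s\xi)'=r^2s\psi+r^2(3s+u')s\xi,\qquad \psi'+3(s\xi)'=(3s+u')\psi+\Gamma\xi .
\]
Substituting these and $s\xi=\sigma-\tilde\sigma$ proves the claim.
\end{proof}

\subsubsection{The spectrum for small $\lambda$}
\begin{lemma}\label{lem:small}
If the equilibrium has $\ell$ shells, then $\Lambda_{\ell+1}(0)<0$. Moreover $\Lambda_2(\lambda_0)<0$.
\end{lemma}
\begin{proof}
We treat the two claims together. For the first let $\lambda=0$. For the second let $\lambda=\lambda_0$ and $\ell=1$. By Lemma~\ref{lem:trap}, the closed gap between the $j$th and $(j+1)$st shells contains a point $x_j$ with $u'(x_j)=0$. Put $x_0=x_-$ and $x_\ell=x_+$. The intervals $J_j=[x_{j-1},x_j]$ are blocks. In both cases Lemma~\ref{lem:trap}, \eqref{eq:lambda0} and $\omega'\geq0$ give
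\[
\Gamma(x_0)\ge0,\qquad\Gamma(x_j)=0\quad(0<j<\ell),\qquad\Gamma(x_\ell)\le0 .
\]
Let $\mathfrak V$ be the space of functions $\xi$ which solve $\xi''=\lambda^2\xi$ on each $J_j$, possibly with jumps at the $x_j$, and for which $\psi=\xi'+u'\xi$ is continuous on $I$. Then $\psi\in H^1(I)$, and $\dim\mathfrak V\ge2\ell-(\ell-1)=\ell+1$.

Let $\xi\in\mathfrak V$ and $\sigma\in H^1_0(I)$, and sum Lemma~\ref{lem:gauge}(b) over the blocks. The terms in $\sigma^2$ and $\sigma\psi$ cancel at interior points and vanish at $x_\pm$. Hence
\begin{equation}\label{eq:nonpos}
\mathfrak m^\lambda[\psi,\sigma]=\sum_{j=1}^{\ell}\Big(\Big[\frac{r^2\Gamma}{s}\tilde\sigma^2\Big]_{\partial J_j}-3\int_{J_j}r^2(\tilde\sigma'^2+\lambda^2\tilde\sigma^2)\,dx\Big)\le0,
\end{equation}
and so $\mathfrak s^\lambda[\psi]\le0$.

We claim that $\psi\in\ker\mathcal S^\lambda$ only if $\xi=0$. Indeed, let $\psi$ be in the kernel and let $\sigma$ be its maximiser. Equality holds in \eqref{eq:nonpos}, so on each $J_j$ the function $\tilde\sigma$ is constant and $\lambda\tilde\sigma=0$. Both $(\psi,\sigma)$ and $(\psi,s\xi)$ solve \eqref{eq:sys1} on $J_j$. Subtracting, and using $F_1=0$,
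\[
0=\big((r^2)''-2N^2\big)\tilde\sigma=-2\sT\tilde\sigma .
\]
Each block contains matter, so $\tilde\sigma=0$. Thus $\xi=\sigma/s$ is continuous and vanishes at $x_\pm$, and $\xi'=\psi-u'\xi$ is continuous as well. Therefore $\xi''=\lambda^2\xi$ on all of $I$, which forces $\xi=0$.

In particular $\xi\mapsto\psi$ is injective on $\mathfrak V$. Choose $\xi\neq0$ with $\psi$ orthogonal to the first $\ell$ eigenfunctions of $\mathcal S^\lambda$. If $\Lambda_{\ell+1}(\lambda)\ge0$, then $\mathfrak s^\lambda[\psi]\le0$ implies $\psi\in\ker\mathcal S^\lambda$, contradicting the claim.
\end{proof}

\subsection{The monotone case}
\subsubsection{The energy of a radial displacement}
\begin{lemma}\label{lem:energy}
Let $\sigma(r)$ be Lipschitz, $k=\D(r\sigma p)$ and $\beta=\dot\sigma+(1-X)\sigma$. Then $((1-\G)k,k)_{\Hs}$ equals
\begin{equation}\label{eq:I}
\mathcal I[\sigma]:=\int_0^Rn\Big\{3P\beta^2-\av{(a\beta+b\sigma)^2}+\big((3-2X)T-X(X+2)W\big)\sigma^2\Big\}dr .
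\end{equation}
\end{lemma}
\begin{proof}
Put $\xi=r\sigma$, $Z=w\sigma$, $\Theta=a(\beta+Z)+b\sigma$ and $Y=\xi\partial_r-\xi'p\,\partial_p$. Then $k=-YE$ and $\phi k=-Yf^0$. By \eqref{eq:static1}, $Y\log(Ap^2)=-2(\beta+Z)$, and therefore
\[
YE=E(X\sigma-\Theta),\quad Y(Ea)=Ea(X\sigma+\Theta-2\beta-2Z),\quad Y(Eb)=Eb(X\sigma+\Theta-2\sigma).
\]
For $g=E,Ea,Eb$, integration by parts gives $\int g\phi k\,d\mu=-(\xi\int gf^0d\mu)'+\int f^0Yg\,d\mu$. Also $(nP\xi)'=n\big(P(\beta+Z)+(T-\mathcal EX)\sigma\big)$ by \eqref{eq:static2}. Hence
\begin{align*}
\int E\phi k\,d\mu&=-(nW\xi)',\\
\int Ea\,\phi k\,d\mu&=n\big(\av{a\Theta}-3P(\beta+Z)-(T-WX)\sigma\big),\\
\int Eb\,\phi k\,d\mu&=-(nT\xi)'+n\big(\av{b\Theta}+(X-2)T\sigma\big).
\end{align*}
The first identity shows that $\eta=-W\xi=-rAZ$. From \eqref{eq:hm}, \eqref{eq:Gform} and $|\phi|=-\phi$ we get
\[
((1-\G)k,k)_{\Hs}=\iint\phi k\,E\big((X\sigma+2Z)+a(Z-\beta)-b\sigma\big)d\mu\,dr-\int n\av{(1-a)^2}Z^2dr .
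\]
Insert the three moments and integrate by parts in $r$; there are no boundary terms. Use
\[
\av{(a(Z-\beta)-b\sigma)\Theta}=\av{a^2}Z^2-\av{(a\beta+b\sigma)^2},\qquad \av{a^2}-3P-\av{(1-a)^2}=-W .
\]
The result is
\[
\int n\Big\{3P\beta^2-\av{(a\beta+b\sigma)^2}+(3-2X)T\sigma^2\Big\}dr+\int n(B_1+B_2)\,dr,
\]
where
\[
B_1=2W\sigma\dot Z-WZ^2,\qquad
B_2=W\sigma(\dot X\sigma+X\dot\sigma)-WX\sigma\beta-(T-WX)Z\sigma .
\]
Since $W\sigma=AZ$ and $(rnA)'=nA(1+2X-w)$, we have $\int nB_1\,dr=-\int nWw(1+2X)\sigma^2dr$. Since $wT=Wz$, \eqref{eq:static2} gives
\[
B_2=W\sigma^2\big(\dot X+X(X-1)-z+wX\big)=W\sigma^2\big(w(1+2X)-X(X+2)\big).
\]
Adding the two contributions proves the lemma.
\end{proof}

\subsubsection{A negative direction}
\begin{lemma}\label{lem:negative}
If the equilibrium has a light ring, then $\mathcal I[\sigma]<0$ for some Lipschitz function $\sigma$.
\end{lemma}
\begin{proof}
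As $X\to0$ at infinity, there is a largest $r_1$ with $X(r_1)=1$, and $0\le X<1$ beyond it. Fix $r_2>\max(r_1,R)$. The integral \eqref{eq:I} may be taken over $(0,r_2)$.

We shall choose a bounded function $\gamma$ and let $\sigma>0$ solve $\dot\sigma=(\gamma+X-1)\sigma$, so that $\beta=\gamma\sigma$. For any function $\theta(r)$,
\[
\av{(a\gamma+b)^2}\ge2\theta(P\gamma+T)-\theta^2\mathcal E .
\]
Hence, for any Lipschitz function $K(r)$, the integrand of \eqref{eq:I} is at most
\begin{equation}\label{eq:riccati}
(rnAK\sigma^2)'-nA\sigma^2\,\mathcal R,
\end{equation}
where
\[
\mathcal R=\dot K+(4X-1+2\gamma-w)K-3y\gamma^2+2\theta(y\gamma+z)-\theta^2(w-y)-(3-2X)z+X(X+2)w .
\]
We arrange that $\mathcal R\geq0$ on each side of $r_1$.

\paragraph{Step 1. Inside the light ring.} Let $v=A^{-1/2}-1$. By \eqref{eq:static1},
\[
\dot v=(1+v)(w-X),\qquad y=X-v-\tfrac12v^2,\qquad 0\le v\le X .
\]
On $(0,r_1)$ take $\gamma=1$ and $\sigma=N$, which is Lipschitz because $X=O(r^2)$. Take a constant $\theta\in\{\frac12,\frac23\}$ and
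\[
K=K_{\rm in}=(3-2\theta)X-X^2-\alpha v,\qquad\alpha=3-2\theta-\theta^2 .
\]
When \eqref{eq:static2} is inserted, the terms in $w$ and $z$ cancel and we are left with
\[
\mathcal R=(7-4\theta)X^2-\alpha\big(3Xv-\tfrac12v^2\big)\ge\big(7-4\theta-\tfrac52\alpha\big)X^2 .
\]
The last coefficient is $\frac58$ for $\theta=\frac12$ and $\frac{23}{18}$ for $\theta=\frac23$. So $\mathcal R\geq0$.

At $r_1$ we have $v\le\sqrt3-1<\frac78$, because $y\ge0$, and
\[
y-K_{\rm in}=\tfrac13+\tfrac29v-\tfrac12v^2\quad(\theta=\tfrac23),\qquad
y-K_{\rm in}=\tfrac34v-\tfrac12v^2\quad(\theta=\tfrac12).
\]
Choose $\theta=\frac23$ if $v(r_1)\le\frac58$, and $\theta=\frac12$ otherwise. Both expressions are concave in $v$. Evaluating the first at $0,\frac58$ and the second at $\frac58,\frac78$, we find
\begin{equation}\label{eq:match}
K_{\rm in}(r_1)\le y(r_1)-\tfrac{35}{128}<y(r_1)-0.2715 .
\end{equation}

\paragraph{Step 2. Outside the light ring.} On $(r_1,r_2)$ take $K=K_{\rm out}=y-\epsilon(X)$. Here $\epsilon$ is the continuous, piecewise affine function on $[0,1]$ given in the table below. It satisfies $\epsilon\ge0.2$ and $\epsilon(1)=0.2715$. On a piece where $\epsilon=\epsilon_0+\epsilon_1X$, take
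\[
\gamma=\gamma_0-X,\qquad\theta=\theta_0-X,\qquad\theta_0=1+\epsilon_1/2,
\]
with $\gamma_0$ as in the table. Where $X(r)$ is a break point either piece may be used, since $\dot X=0$ almost everywhere on that set. Inserting \eqref{eq:static2}, the terms in $z$ cancel and
\[
\mathcal R=(w-2y)(c+y)+\Phi_0+\Phi_1y+2y^2,
\]
where $c,\Phi_0,\Phi_1$ are the following affine functions of $X$:
\begin{align*}
c&=\epsilon_0-\epsilon_1-\theta_0^2+(3+\epsilon_1)X,\\
\Phi_0&=(1-2\gamma_0)\epsilon_0+2\big((1-\gamma_0)\epsilon_1-\epsilon_0\big)X,\\
\Phi_1&=2c-1+2\gamma_0+(\theta_0-\gamma_0)(\theta_0+3\gamma_0-4X).
\end{align*}
The table lists their exact values at the two endpoints of each piece.
\[
\begin{array}{c|c|l|l|l|l}
\epsilon(X)&\gamma_0&X&c&\Phi_0&\Phi_1\\\hline
0.287-0.4X&0&0&0.047&0.287&-0.266\\
&&0.2&0.567&0.0122&\phantom{-}0.134\\\hline
0.227-0.1X&0.1&0.2&0.0045&0.0548&-0.4085\\
&&0.27&0.2075&0.01042&-0.2405\\\hline
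0.2&0.1&0.27&0.01&0.052&-0.582\\
&&0.35&0.25&0.02&-0.39\\\hline
0.1615+0.11X&0.1&0.35&0.026975&0.08545&-0.789025\\
&&1&2.048475&0.0042&\phantom{-}0.770975
\end{array}
\]
In every row $c>0$, $\Phi_0>0$, and either $\Phi_1>0$ or $\Phi_1^2<8\Phi_0$. So for each $y\ge0$, both $c$ and $\Phi_0+\Phi_1y+2y^2$ are positive at the endpoints of each piece. Being affine in $X$, they are positive on the whole piece. Since $w\ge2y$, we conclude that $\mathcal R\ge0$.

\paragraph{Step 3. Matching.} The function $\sigma$ defined by these choices of $\gamma$ is positive and Lipschitz on $[0,r_2]$. Integrating \eqref{eq:riccati} over the two intervals gives
\[
\mathcal I[\sigma]\le\big(rnA\sigma^2(K_{\rm in}-K_{\rm out})\big)(r_1)+\big(rnA\sigma^2K_{\rm out}\big)(r_2).
\]
The first term is negative by \eqref{eq:match}. The second is negative because $y(r_2)=0$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}
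\subsection{The massless case}
\subsubsection{Existence of a non-trivial kernel}
By Lemmas~\ref{lem:large} and~\ref{lem:small}, each of the continuous functions $\Lambda_2,\dots,\Lambda_{\ell+1}$ is negative at $0$ and positive for large $\lambda$. So each vanishes somewhere in $(0,\infty)$, and
\[
\sum_{\lambda>0}\dim\ker\mathcal S^\lambda\ge\ell .
\]
Likewise $\Lambda_2$ vanishes at some $\lambda>\lambda_0$. Theorem~\ref{thm1} is therefore a consequence of the next lemma.

\subsubsection{Existence of a growing mode}
\begin{lemma}
For $\lambda>0$ there is a linear injection of $\ker\mathcal S^\lambda$ into the space of solutions of \eqref{eq:lin}.
\end{lemma}
\begin{proof}
Let $(\psi,\sigma)\in H^2\times H^2$ solve \eqref{eq:sys}--\eqref{eq:bc}, and let $\tilde k$ solve \eqref{eq:lin1} with $\chi=\kappa\psi$. We omit the factor $e^{\lambda t}$ from variations.

\paragraph{Step 1. The constraints hold.} Extend $\psi$ to $\mathbb R$ in any $H^2$ manner. Testing the Vlasov equation against $\zeta(x)E$ and $\zeta(x)p$, with weight $\phi$, gives the linearisation of \eqref{eq:cons} on $\mathbb R$:
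\[
\lambda\,\delta\sE+(\delta\sJ)'=\lambda\sT\psi,\qquad\lambda\,\delta\sJ+(\delta\sP)'=-\sT\psi'-u'\,\delta\sT .
\]
In particular $\delta\sJ\in H^1(\mathbb R)$. It is supported in $I$, so $\delta\sJ(x_\pm)=0$.

The identity \eqref{eq:bianchi} used only \eqref{eq:cons} and the product rule, so its linearisation holds in distributions in the interior of $I$. As $\delta F_1=\delta F_2=0$, it reads $(\partial_x\mp\lambda)\delta C_\pm=0$. Thus $\delta C_\pm=c_\pm e^{\pm\lambda x}$ for some constants $c_\pm$. On the other hand,
\[
\tfrac14(\delta C_+-\delta C_-)=\lambda r^2(\sigma'-s\psi-\omega'\sigma)-\delta\sJ ,
\]
and by \eqref{eq:bc} this vanishes at both $x_-$ and $x_+$. Hence $c_+=c_-=0$. All linearised Einstein equations in the $(t,x)$-plane now hold on $I$.

\paragraph{Step 2. Return to Schwarzschild coordinates.} Let $\xi=-\sigma/s$ and $\tau'=\lambda\xi$. We add to the perturbation the Lie derivative of the equilibrium along $e^{\lambda t}(\tau\partial_t+\xi\partial_x)$. Its components are
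\begin{gather*}
\delta r=r'\xi,\qquad\delta\log N=\lambda\tau+\omega'\xi,\qquad\delta\log\sqrt{g_{xx}}=\xi'+\omega'\xi,\qquad\delta g_{tx}=0,\\
\delta f=\phi\,\D(\tau E-\xi p).
\end{gather*}
It solves the linearised Vlasov equation by \eqref{eq:gaugeV}. It solves the linearised Einstein equations in the $(t,x)$-plane by covariance. These contain two derivatives of $r$ and one derivative of the other metric coefficients, so the regularity $\tau,\xi\in H^2$ and $r,\omega\in W^{3,\infty}$ is sufficient.

The sum has $\delta r=0$ and $\delta g_{tx}=0$. It is thus a perturbation in Schwarzschild coordinates, namely
\[
k=\tilde k+\D(\tau E-\xi p),\qquad\frac{\eta}{rA}=\psi+\sigma+\xi'+\omega'\xi,\qquad
\nu=\frac{2\eta}{rA}+\lambda\tau-\xi',
\]
and it satisfies the four equations in \eqref{eq:lin} over $I$. By \eqref{eq:bc}, $\eta=0$ at $x_\pm$. We fix the constant of integration in $\tau$ by requiring $\nu(R)=0$. Extending $\eta$ by zero and $\nu$ by constants gives a solution of \eqref{eq:lin} for all $r>2M_0$.

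\paragraph{Step 3. Injectivity.} If $\eta=\nu=0$, then $\xi'=\lambda\tau$, so $\xi''=\lambda^2\xi$. Since $\xi(x_\pm)=0$ we get $\xi=0$. Then $\sigma=0$, and the formula for $\eta$ gives $\psi=0$.
\end{proof}

\subsection{The monotone case}
\begin{lemma}\label{lem:BS}
If $((1-\G)k_0,k_0)_{\Hs}<0$ for some $k_0$ in the range of $\D$, then there is a growing mode.
\end{lemma}
\begin{proof}
Since $\G$ is compact, Lemma~\ref{lem:Q}(a) shows that the compact self-adjoint operators $\mathcal P^\lambda\G\mathcal P^\lambda$ are norm continuous on $[0,\infty)$ and tend to $0$ as $\lambda\to\infty$. The range of $\D$ is orthogonal to $\ker\D$, so $\mathcal P^0k_0=k_0$. Thus the top of the spectrum exceeds $1$ at $\lambda=0$, and it equals $1$ at some $\lambda>0$.

Let $0\neq g=\mathcal P^\lambda\G\mathcal P^\lambda g$, and put $\chi=\G\mathcal P^\lambda g$. This function is even and nonzero. Let $k$ solve \eqref{eq:lin1}. Its even part is $(\mathcal P^\lambda)^2\chi=\mathcal P^\lambda g$, so $\G k=\chi$. Hence $k\neq0$, and \eqref{eq:lin1}--\eqref{eq:lin3} hold.

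Finally, test \eqref{eq:lin1} against $\zeta(r)E$, with $\zeta$ Lipschitz and zero for large $r$. Since $\chi$ is even, we obtain
\[
\lambda\int\zeta\,(n\eta)'\,dr=\iint\zeta'E\,\partial_pE\,\phi k\,d\mu\,dr .
\]
As $\eta(0)=0$, this is \eqref{eq:lin4}.
\end{proof}

Lemmas~\ref{lem:energy}, \ref{lem:negative} and~\ref{lem:BS} prove the first assertion of Theorem~\ref{thm2}. The function $X$ is continuous and vanishes at the centre. The absence of light rings therefore means $X<1$ everywhere, which by \eqref{eq:static1} is $3m+rP<r$. This gives the second assertion.

\section{Properties of the operators}\label{sec:properties}
\subsection{The massless case}
\begin{lemma}\label{lem:S}
(a) The operators $\K^\lambda$, $\lambda\ge0$, are symmetric and uniformly bounded on $L^2(I)$. As maps $H^1(I)\to L^2(I)$ they are norm continuous in $\lambda$.

(b) The form $\mathfrak s^\lambda$, with domain $H^1(I)$, is closed and bounded below in $L^2(I)$. The associated operator $\mathcal S^\lambda$ has compact resolvent, and its ordered eigenvalues are continuous in $\lambda\in[0,\infty)$.
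\end{lemma}
\begin{proof}
(a) By \eqref{eq:adm}, $q$ is bounded and the map $\iota\psi=\kappa\psi$ is bounded from $L^2(I)$ to $\Hs$. We have $\K^\lambda=q+\iota^*\operatorname{sgn}\phi\,(1-\Q^\lambda)\iota$. By Lemma~\ref{lem:Q}(a) this family is symmetric, uniformly bounded and strongly continuous. Composing with the compact embedding $H^1(I)\subset L^2(I)$ gives norm continuity.

(b) By Poincar\'e's inequality, $\int_Ir^2(\sigma'^2+\lambda^2\sigma^2)$ is coercive on $H^1_0(I)$ for all $\lambda\geq0$. So the maximiser $\sigma$ is a bounded linear function of $\psi\in H^1(I)$, norm continuous in $\lambda$. With (a), $\mathfrak s^\lambda$ is a norm continuous family of bounded quadratic forms on $H^1(I)$.

Now use \eqref{eq:lower}, which relies only on (a), with $\lambda=1$. There $\psi_1$ is determined by the two boundary values of $\psi$, so $\|\psi_1\|_{H^1}\le C\|\psi\|_{L^\infty}$. For the same trial function $\sigma$, the difference $\mathfrak m^\lambda-\mathfrak m^1$ is bounded by $C(1+\lambda^2)\|\psi\|_{L^\infty}^2$. Since $\|\psi\|^2_{L^\infty}\le C\|\psi\|_{L^2}\|\psi\|_{H^1}$, we obtain
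\[
\mathfrak s^\lambda[\psi]\ge c_1\|\psi\|^2_{H^1}-C_1\|\psi\|^2_{L^2},\qquad c_1>0,
\]
locally uniformly in $\lambda\ge0$. The assertions follow from Rellich's theorem and the min-max principle.
\end{proof}

\subsection{The monotone case}
\begin{lemma}\label{lem:G}
$\G$ is compact and self-adjoint on $\Hs$, and \eqref{eq:Gform} holds.
\end{lemma}
\begin{proof}
Let $\bar k(r)^2=\int|\phi|k^2d\mu$, so that $\|\bar k\|_{L^2}=\|k\|_{\Hs}$. By \eqref{eq:adm}, \eqref{eq:hm} and the Cauchy--Schwarz inequality,
\[
|(n\eta)'|\le Cr\bar k,\qquad|\eta|\le Cr\int_0^r\bar k,\qquad|\nu'|\le C(\bar k+|\eta|).
\]
By Hardy's inequality, $k\mapsto(\eta/r,\nu)$ is bounded from $\Hs$ to $H^1(0,R)^2$, hence compact into $C([0,R])^2$. Since $|\G k|\le CE(|\nu|+|\eta|/r)$ and $E\in\Hs$, the operator $\G$ is compact.

For $k_1,k_2\in\Hs$, equation \eqref{eq:lin2} and the boundary conditions give
\[
\iint\phi k_2E\nu_1\,d\mu\,dr=\int\nu_1(n\eta_2)'\,dr=-\int n\eta_2\nu_1'\,dr .
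\]
Using \eqref{eq:lin3} and $|\phi|=-\phi$, we find
\[
-(\G k_1,k_2)_{\Hs}=\iint\big(nh_m\phi\,(\eta_1k_2+\eta_2k_1)+nh_{mm}\eta_1\eta_2f^0\big)d\mu\,dr ,
\]
which is symmetric in $k_1$ and $k_2$.
\end{proof}

\section{Examples of equilibria}\label{sec:examples}
\paragraph{Smooth solutions.} Let $f^0\ge0$ be a nontrivial static solution of class $C^2$ with compact support in $\{r>2M_0,\ L\ge0\}$. By Sard's theorem almost every trajectory in its support is a closed curve. Such a curve is symmetric in $p$, so $f^0$ is even in $p$ and $|\partial_pf^0|\le C|p|$. Hence $\phi=\partial_pf^0/\partial_pE$ is bounded, and the Vlasov equation gives $\partial_rf^0=\phi\,\partial_rE$. For fixed $L$ the flow preserves $df^0$ and $dE$, and so it preserves $\phi$. Thus $f^0$ is admissible.

\paragraph{Polytropes.} Suppose that on each shell $f^0=F(E,L)$, where $F$ is bounded, vanishes for large $E$, and is absolutely continuous in $E$ with $|\partial_EF|\le g(E)$ for some $g\in L^1$. Polar coordinates in momentum space give $\int|\phi|\,d\mu\le Cr^2\|g\|_{L^1}$, so the equilibrium is admissible. This covers
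\begin{equation}\label{eq:poly}
F=(E_0-E)_+^{k_1}(L-L_0)_+^{k_2},\qquad k_1>0,\quad k_2\ge0 .
\end{equation}
Theorem~\ref{thm1} therefore applies to the photon shells of \cite{AFT} with these exponents. As $2M/R\to8/9$, the bound \eqref{eq:rate} tends to $8\sqrt3/(81M)\approx0.171/M$. Theorem~\ref{thm2} applies to every regular massive solution of the form \eqref{eq:poly} with $\max2m/r\ge2/3$, in particular to the thin shells of \cite{A07} with these exponents.

\paragraph{Nested shells.} For every $\ell$, Andr\'easson \cite{A21} constructs static massless solutions with $\ell$ shells. On each shell $F$ has the form \eqref{eq:poly}, but with $k_1=0$ and $k_2=\frac12$, so it is discontinuous. The scaling freedom of massless particles (see \cite{Gundlach1}) removes the discontinuity.

Indeed, the map $(p,L)\mapsto(cp,c^2L)$ multiplies $E$ by $c$ and $d\mu$ by $c^3$. So $c^4F(cE,c^2L)$ has the same energy-momentum tensor as $F$. Let $0\le\vartheta\in C_c((1,2))$ have integral one, and on each shell replace $F$ by
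\[
\widetilde F(E,L)=\int_0^{E_0/E}\vartheta(c)\,c^4\,(c^2L-L_0)_+^{1/2}\,dc .
\]
This is a static solution with the same metric, and $\partial_E\widetilde F$ is bounded on its support. It is therefore admissible. By Theorem~\ref{thm1}, there are static massless solutions with arbitrarily many growing modes.

\end{document}
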